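\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\Dh}{{\mathcal D}}
\newcommand{\Eh}{{\mathcal E}}
\newcommand{\Gh}{{\mathcal G}}
\newcommand{\Kh}{{\mathcal K}}
\newcommand{\Mh}{{\mathcal M}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\Qh}{{\mathcal Q}}
\newcommand{\Uh}{{\mathcal U}}
\newcommand{\Wh}{{\mathcal W}}
\newcommand{\Zh}{{\mathcal Z}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Mp}{M_{p^{\infty}}}

\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\bn}{\par\bigskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stmt}[1]{\noindent{\sc #1:}\ \itshape}{\par\smallskip}
\newenvironment{nproof}{\par\noindent{\sc Proof:}}{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

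\title[Finite forms and prime factors]{Finite forms and prime factors of strongly self-absorbing $C^{*}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}

\begin{abstract}
Call a simple, separable, unital, nuclear, $\Zh$-stable $C^*$-algebra $B$ with unique tracial state a finite form of the Kirchberg algebra $B\otimes\Oh_\infty$. Without assuming the UCT or quasidiagonality, we show that a unital Kirchberg algebra has a finite form exactly when it embeds unitally into the corona of the Razak--Jacelon algebra. This determines which $\KK$-types belong to stably finite strongly self-absorbing $C^*$-algebras. We deduce that the strongly self-absorbing $C^*$-algebras form a distributive lattice, and that each quasidiagonal one is uniquely a tensor product, over the primes $p$, of strongly self-absorbing subalgebras of $\Mp$. Each factor is $\Mp$ or projectionless. Finally, if $\Zh$ is the only quasidiagonal projectionless example, then every strongly self-absorbing $C^*$-algebra satisfies the UCT modulo each prime, and those which embed into $\Qh\otimes\Oh_\infty$ are the known ones.
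\end{abstract}

\maketitle

\section{Introduction}

The classification of nuclear $C^*$-algebras in Elliott's program rests on tensorial absorption of a few special algebras: the Jiang--Su algebra $\Zh$, the UHF algebras of infinite type, the tensor products of these with $\Oh_\infty$, and $\Oh_2$. Toms and Winter isolated the property they share, strong self-absorption, and asked whether there are stably finite examples besides $\Zh$ and the UHF algebras (\cite{TW}, 5.11). We refer to the algebras just listed as the \emph{known} ones. They are precisely the strongly self-absorbing algebras satisfying the Universal Coefficient Theorem (UCT), by \cite{TWW} and the classification results used there. What remains of the question is thus a case of the UCT problem; see \cite{W2} and Problems XIII--XVI of \cite{STW}.

A good deal can be said without the UCT. Strongly self-absorbing algebras are $\Zh$-stable (\cite{W1}), and they are idempotents for the tensor product in $\KK$-theory (\cite{DW}). By work of Dadarlat and R{\o}rdam (\cite{DR}), the purely infinite ones correspond exactly to the nuclear idempotents. Schafhauser has shown that a stably finite one is also determined by its unital $\KK$-type (\cite{S}). On the stably finite side this leaves the existence problem: which idempotents occur? The usual constructions of simple finite algebras from prescribed invariants use building blocks with many finite-dimensional representations, and an abstract $\KK$-type does not come with these.

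We solve the existence problem, and do so for arbitrary unital Kirchberg algebras. Such an algebra is the $\Oh_\infty$-stabilisation of a simple nuclear algebra with unique trace if and only if it embeds unitally into the corona of the Razak--Jacelon algebra $\Wh$ (Theorem \ref{forms}). The finite algebra is a limit of extensions of Kirchberg algebras by $\Wh$. At each stage the quotient carries the $\KK$-theory and the ideal carries the trace. The connecting maps place each stage inside the next quotient, which makes the limit simple.

With this in hand we can produce new strongly self-absorbing algebras from given ones. Any two, $\Dh$ and $\Eh$, have a greatest common tensor factor $\Dh\wedge\Eh$, and this operation distributes over countable tensor products (Theorem \ref{lattice}). Let $\Qh$ denote the universal UHF algebra. Every strongly self-absorbing $\Dh$, finite or not, is determined by $\Dh\otimes\Qh$ and its \emph{prime factors} $\Dh\wedge\Mp$. If $\Dh$ is quasidiagonal, it is the tensor product of its prime factors, and these can be prescribed independently (Theorem \ref{factorisation}). A prime factor is either $\Mp$ or projectionless (Theorem \ref{projectionless}).

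Toms and Winter divided their question into a projectionless case and a case with many projections. It turns out that the first governs the second for quasidiagonal algebras, and that it governs the torsion part of the purely infinite problem as well (Theorem \ref{equivalences}). For instance, if some unknown strongly self-absorbing algebra embeds unitally into $\Qh\otimes\Oh_\infty$, then some $\Mp$ has a projectionless strongly self-absorbing tensor factor other than $\Zh$.

We do not settle the question of Toms and Winter. Our results describe the class of all strongly self-absorbing algebras whatever the answer may be. If the known list is complete, their statements about this class reduce to familiar facts.

Several ideas are borrowed. The use of the mapping cone of the unit comes from \cite{DR}. The algebra in \ref{join} is modelled on the generalised dimension drop algebras of R{\o}rdam and Winter (\cite{RW}). At the level of $\KK$-theory, the lattice operations are those of Balmer and Favi (\cite{BF}), and the splitting into primes is the usual one from homotopy theory. Extensions by $\Wh$ were studied by Lin and Ng (\cite{LN}). The passage from $\KK$-equivalence to isomorphism relies throughout on the Kirchberg--Phillips theorem and on \cite{S}.

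\section{Idempotents in $\KK$-theory}

Apart from multiplier algebras, coronas and ultrapowers, all $C^*$-algebras are separable and nuclear. In particular all extensions are semisplit and stay exact under tensor products. We write $\simeq$ for $\KK$-equivalence. A class in $\KK(A,B)$ is \emph{unital} if it sends $[\be_A]$ to $[\be_B]$.

\bn\label{basics}
We recall some facts from \cite{TW}. A unital $C^*$-algebra $\Dh\ncong\C$ is strongly self-absorbing when $\id_\Dh\otimes\be_\Dh:\Dh\to\Dh\otimes\Dh$ is approximately unitarily equivalent to an isomorphism. Such an algebra is simple and isomorphic to $\Dh^{\otimes\infty}$. Either it is purely infinite, or it has a unique tracial state; we call it \emph{infinite} or \emph{finite} accordingly. Countable tensor products of strongly self-absorbing algebras are strongly self-absorbing, by 1.8 and 1.9 of \cite{TW}.

For strongly self-absorbing $\Dh$ and $\Eh$, write $\Dh\le\Eh$ if $\Dh$ embeds unitally into $\Eh$. Since $\Eh$ has an approximately central sequence of unital endomorphisms, Theorem 2.2 of \cite{TW} shows that this is equivalent to $\Eh\cong\Eh\otimes\Dh$, and also to the existence of a unital embedding of $\Dh$ into the ultrapower $\Eh_\omega$. In particular, $\Dh$ is quasidiagonal if and only if $\Dh\le\Qh$. The relation $\le$ is a partial order on isomorphism classes (\cite{TW}, 5.12), with least element $\Zh$ (\cite{W1}). As $\Eh\cong\Eh^{\otimes\infty}$, the tensor product of a countable family is its supremum.

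\bn\label{rigidity}
The next result is part of the Kirchberg--Phillips theorem when there are no traces (\cite{Ph}, \cite{R}), and is due to Schafhauser otherwise (\cite{S}). It does not require the UCT.

\begin{stmt}{Theorem}
Let $A$ and $B$ be simple, unital and $\Zh$-stable. Let $\varphi:A\to B$ be a unital $*$-homomorphism which is a $\KK$-equivalence and induces a bijection of tracial state spaces. Then $\varphi$ is approximately unitarily equivalent to an isomorphism.
\end{stmt}

We shall also use the existence part of the Kirchberg--Phillips theorem: a unital $\KK$-class between unital Kirchberg algebras is induced by a unital $*$-homomorphism.

\bn\label{local}
For a unital $C^*$-algebra $A$, set
\[
C_A=\{f\in C_0([0,\infty),A) \mid f(0)\in\C\be_A\}.
\]
Then $X\otimes C_A$ is the mapping cone of $\id_X\otimes\be_A:X\to X\otimes A$.

\begin{stmt}{Definition}
$X$ is $A$-local if $\id_X\otimes\be_A$ is a $\KK$-equivalence, that is, if $X\otimes C_A\simeq0$. We call $A$ idempotent if it is $A$-local. For idempotent $A$ and $B$, we write $A\preceq B$ if $B$ is $A$-local.
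\end{stmt}

These notions depend only on the unital $\KK$-equivalence class of $A$. Strongly self-absorbing algebras are idempotent, because the approximate unitary equivalence in their definition can be taken asymptotic (\cite{DW}, together with \cite{W1}).

Call a class of $C^*$-algebras \emph{closed} if it is preserved by $\KK$-equivalence, suspension and sequential inductive limits, and if it contains the third term of an extension whenever it contains the other two. The UCT class is closed. So is the class of $\KK$-contractible algebras, by the six-term and Milnor exact sequences (\cite{RS}). Hence the $A$-local algebras form a closed class. This class is also preserved by $\KK$-retracts and by tensoring with arbitrary algebras.

\bn\label{order}
\begin{stmt}{Lemma}
Let $A$ and $B$ be idempotent.
\begin{itemize}
\item[(i)] If $A\preceq B$, then every $B$-local algebra is $A$-local.
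\item[(ii)] $A\preceq B$ if and only if $\KK(A,B)$ contains a unital class.
\item[(iii)] $A\preceq B\preceq A$ if and only if $A$ and $B$ are unitally $\KK$-equivalent.
\end{itemize}
Moreover, if $X$ is $A_n$-local for each member of a countable family of unital algebras, then $X$ is $\bigotimes_nA_n$-local.
\end{stmt}

\begin{nproof}
(i) If $X$ is $B$-local, then $X\simeq X\otimes B$, and the latter is $A$-local.

(ii) If $A\preceq B$, compose $A\to B\otimes A$ with the inverse of the $\KK$-equivalence $B\to B\otimes A$. Conversely, given a unital class, the $\KK$-equivalence $B\to B\otimes B$ factors through $B\otimes A$. So $B$ is a retract of an $A$-local algebra.

(iii) If $A\preceq B\preceq A$, both $A\to A\otimes B$ and $B\to A\otimes B$ are $\KK$-equivalences. The converse follows from (ii).

For the last statement, each map $X\otimes A_1\otimes\dots\otimes A_{n-1}\to X\otimes A_1\otimes\dots\otimes A_n$ is a $\KK$-equivalence. Thus $X\otimes C_{A_1\otimes\dots\otimes A_n}\simeq0$ for all $n$, and we pass to the limit.
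\end{nproof}

\bn\label{comparison}
\begin{stmt}{Proposition}
Let $\Dh$ and $\Eh$ be strongly self-absorbing. Then $\Dh\le\Eh$ if and only if $\Dh\preceq\Eh$ and, in addition, $\Dh$ is finite or $\Eh$ is infinite.
\end{stmt}

\begin{nproof}
The conditions are necessary, by \ref{order}(ii) and because traces restrict. If they hold, then $\Eh\to\Eh\otimes\Dh$ is a $\KK$-equivalence, and either both algebras have exactly one tracial state or both have none. So $\Eh\cong\Eh\otimes\Dh$ by \ref{rigidity}.
\end{nproof}

\bn\label{join}
For unital $A$ and $B$, let
\[
A\star B=\{f\in C([0,1],A\otimes B)\mid f(0)\in A\otimes\be_B,\ f(1)\in\be_A\otimes B\}.
\]

\begin{stmt}{Lemma}
We have $C_{A\star B}\cong C_A\otimes C_B$. If $A$ and $B$ are idempotent, then $A\star B$ is idempotent, and it is a greatest lower bound of $A$ and $B$ for $\preceq$.
\end{stmt}

\begin{nproof}
The algebra $C_A\otimes C_B$ consists of those $f\in C_0([0,\infty)^2,A\otimes B)$ with
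\[
f(s,0)\in A\otimes\be_B,\qquad f(0,t)\in\be_A\otimes B,\qquad f(0,0)\in\C\be
\]
for all $s$ and $t$. Polar coordinates on the quadrant identify it with $C_{A\star B}$.

Now let $A$ and $B$ be idempotent. By the first statement both are $(A\star B)$-local. On the other hand, suppose that both are $G$-local for some unital $G$. Then so is $A\star B$, in view of the extension
\[
0\to C_0((0,1))\otimes A\otimes B\to A\star B\to A\oplus B\to0 .
\]
Taking $G=A\star B$ shows that $A\star B$ is idempotent. Taking for $G$ any lower bound of $A$ and $B$ shows that $G\preceq A\star B$.
\end{nproof}

\section{Finite forms of Kirchberg algebras}

\bn\label{W}
Let $\Wh$ be the Razak--Jacelon algebra (\cite{J}). It is simple, nonunital and $\KK$-contractible, and it has a unique tracial state and no unbounded traces. For $I\cong\Wh$ we write $\Ch(I)=\Mh(I)/I$ for the corona algebra. We need three facts.
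\begin{itemize}
\item[(a)] If $A$ is simple, with a unique tracial state and no unbounded traces, then $A\otimes\Wh\cong\Wh$ (\cite{EGLN} and \cite{CE}; see also \cite{N}). The UCT is not assumed for $A$.
\item[(b)] $\Ch(\Wh)$ is simple and purely infinite, since $\Wh$ has continuous scale (\cite{L1}, \cite{L2}; see also \cite{LN}).
\item[(c)] If $h\in\Ch(\Wh)$ is positive and not invertible, then $hx=0$ for some nonzero $x\in\Ch(\Wh)$.
\end{itemize}
For (c), functional calculus solves the conditions $\|x\|=1$ and $\|hx\|=0$ to within any tolerance. They then have an exact solution, because the corona of a $\sigma$-unital algebra is countably degree-one saturated (\cite{FH}).

\bn\label{kumjian}
Let $A$ be unital, and let $\pi$ be a faithful unital representation of $A$ on a separable Hilbert space $H$, with no nonzero compact operator in its range. Let $T(A,\pi)$ be the Toeplitz--Pimsner algebra of the correspondence $H\otimes A$, on which $A$ acts from the left through $\pi$. By results of Kumjian and Pimsner (\cite{Ku}, \cite{Pi}), $T(A,\pi)$ is a Kirchberg algebra, and the unital inclusion $A\subset T(A,\pi)$ is a $\KK$-equivalence.

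The universal property of the Toeplitz--Pimsner algebra gives the following. Suppose $A$ is a unital subalgebra of $M$, and $t:H\to M$ is linear with
\begin{equation}\label{toeplitz}
t(\xi)^*t(\eta)=\langle\xi,\eta\rangle\be,\qquad at(\xi)=t(\pi(a)\xi)\qquad(\xi,\eta\in H,\ a\in A).
\end{equation}
Then $\xi\otimes b\mapsto t(\xi)b$ is a representation of the correspondence, so the inclusion of $A$ extends to a unital $*$-homomorphism $T(A,\pi)\to M$.

\bn\label{enlarge}
The point of the next lemma is that this construction can be carried out exactly inside the corona.

\begin{stmt}{Lemma}
Let $A\subset\Ch(\Wh)$ be a separable, nuclear, primitive subalgebra containing the unit. Then there is a Kirchberg algebra $K$ with $A\subset K\subset\Ch(\Wh)$, such that the inclusion $A\subset K$ is a $\KK$-equivalence.
\end{stmt}

\begin{nproof}
Choose a pure state $\rho$ on $A$ whose GNS representation $(\pi_\rho,H_\rho,\xi_\rho)$ is faithful. Put $L=\{a\in A\mid\rho(a^*a)=0\}$. As $\rho$ is pure, $\ker\rho=L+L^*$ (\cite{Pe}, 3.13.6). Let $h$ be a strictly positive contraction in $L\cap L^*$, so that $ah^{1/n}\to a$ for all $a\in L$. Since $\rho(h)=0$, the element $h$ is not invertible.

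By \ref{W}(c) there is a nonzero $x\in\Ch(\Wh)$ with $hx=0$. By \ref{W}(b) there is $y$ with $y^*x^*xy=\be$. Then $v=xy$ is an isometry with $hv=0$. Hence $Lv=0$, and $v^*(\ker\rho)v=0$. In other words,
\[
v^*av=\rho(a)\be\qquad(a\in A).
\]

Using \ref{W}(b) again, choose isometries $s_1,s_2,\dots\in\Ch(\Wh)$ with orthogonal ranges. For $a,b\in A$ we have
\[
(avs_k)^*(bvs_l)=\delta_{kl}\,\rho(a^*b)\be .
\]
Therefore $t(\pi_\rho(a)\xi_\rho\otimes\delta_k)=avs_k$ defines a linear isometry $t:H_\rho\otimes\ell^2\to\Ch(\Wh)$. It satisfies \eqref{toeplitz} for $\pi=\pi_\rho\otimes\be$. This representation is faithful and has infinite multiplicity, so \ref{kumjian} applies. The resulting $*$-homomorphism $T(A,\pi)\to\Ch(\Wh)$ is injective by simplicity. Let $K$ be its image.
\end{nproof}

\bn\label{forms}
\begin{stmt}{Theorem}
For a unital Kirchberg algebra $K$, the following are equivalent:
\begin{itemize}
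\item[(i)] There is a simple, unital, $\Zh$-stable $C^*$-algebra $B$ with a unique tracial state such that $K\cong B\otimes\Oh_\infty$.
\item[(ii)] $K$ embeds unitally into $\Ch(\Wh)$.
\end{itemize}
\end{stmt}

\begin{nproof}
(i) $\Rightarrow$ (ii): By \ref{W}(a) there is a unital $*$-homomorphism
\[
B\to\Mh(B\otimes\Wh)\cong\Mh(\Wh)\to\Ch(\Wh).
\]
It is injective since $B$ is simple. Lemma \ref{enlarge} yields a unital Kirchberg subalgebra of $\Ch(\Wh)$ which is unitally $\KK$-equivalent to $B$, and hence to $K$. By the Kirchberg--Phillips theorem it is isomorphic to $K$.

(ii) $\Rightarrow$ (i): Call a pair $(E,I)$ \emph{admissible} if $I\cong\Wh$, if $I\subset E\subset\Mh(I)$ with $\be\in E$, and if $E/I$ is a Kirchberg algebra. Such an $E$ is separable and nuclear, and it has three further properties.

First, the quotient map $E\to E/I$ is a $\KK$-equivalence, since $I\simeq0$.

Second, $I$ is simple and essential, so every nonzero ideal of $E$ contains $I$. As $E/I$ is simple, the only ideals of $E$ are $0$, $I$ and $E$. In particular $E$ is prime, and being separable it is primitive.

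Third, $E$ has exactly one tracial state. The tracial state of $I$ extends canonically to a tracial state $\tau$ on $\Mh(I)$. Let $\sigma$ be any tracial state on $E$, and let $(e_k)$ be an approximate unit of $I$. Then $\sigma|_I=\lambda\tau|_I$ for some $\lambda\ge0$, and
\[
\lambda\tau(x)=\lim_k\sigma(x^{1/2}e_kx^{1/2})\le\sigma(x)\qquad(x\in E_+).
\]
So $\sigma-\lambda\tau$ is a positive trace which factors through the purely infinite algebra $E/I$. It must vanish, whence $\sigma=\tau$.

Given an admissible pair $(E,I)$, we construct another one. Let $I'=I\otimes\Wh$, which is isomorphic to $\Wh$ by \ref{W}(a). Let $q:\Mh(I')\to\Ch(I')$ be the quotient map, and define
\[
j:E\to\Mh(I'),\qquad j(x)=x\otimes\be .
\]
We claim that $q\circ j$ is injective. Let $(f_k)$ be an approximate unit of positive contractions in $\Wh$. Since $\Wh$ is not unital, $\|\be-f_k\|=1$. If $x\otimes\be\in I\otimes\Wh$, then
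\[
\|x\|=\|x\otimes(\be-f_k)\|\longrightarrow0,
\]
so $x=0$.

By Lemma \ref{enlarge} there is a Kirchberg algebra $K'$ with $q(j(E))\subset K'\subset\Ch(I')$, such that $q\circ j:E\to K'$ is a $\KK$-equivalence. Put $E'=q^{-1}(K')$. Then $(E',I')$ is admissible, and $j$ maps $E$ unitally into $E'$. Since $q|_{E'}$ and $q\circ j$ are $\KK$-equivalences, so is $j:E\to E'$. If $x\in E$ is nonzero, then $j(x)\notin I'$, so $j(x)$ generates $E'$ as an ideal.

Now regard $K$ as a unital subalgebra of $\Ch(\Wh)$, and let $E_0\subset\Mh(\Wh)$ be its preimage. Starting from the admissible pair $(E_0,\Wh)$ and iterating, we obtain unital embeddings
\[
E_0\to E_1\to E_2\to\cdots .
\]
Let $B_0$ be the limit. It is separable, unital and nuclear. It is simple, because a nonzero ideal meets some $E_n$ and then contains the unit of $E_{n+1}$. It has a unique tracial state, because each $E_n$ does. The connecting maps are $\KK$-equivalences, so the Milnor sequence shows that $\KK(B_0,Y)\to\KK(E_0,Y)$ is bijective for all $Y$. Hence $E_0\to B_0$ is a $\KK$-equivalence.

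Thus $B=B_0\otimes\Zh$ is unitally $\KK$-equivalent to $E_0$, and so to $K$. The Kirchberg--Phillips theorem gives $B\otimes\Oh_\infty\cong K$.
\end{nproof}

\bn\label{existence}
We can now say which idempotents come from strongly self-absorbing algebras. Part (i) below is due to Dadarlat and R{\o}rdam, and the uniqueness in (ii) to Schafhauser.

\begin{stmt}{Theorem}
Let $A$ be idempotent.
\begin{itemize}
\item[(i)] Up to isomorphism, exactly one infinite strongly self-absorbing algebra $K$ is unitally $\KK$-equivalent to $A$.
\item[(ii)] At most one finite strongly self-absorbing algebra is unitally $\KK$-equivalent to $A$. It exists if and only if $K$ embeds unitally into $\Ch(\Wh)$.
\item[(iii)] It exists whenever $A\preceq\Dh$ for some finite strongly self-absorbing $\Dh$.
\end{itemize}
In particular, $\Dh\mapsto\Dh\otimes\Oh_\infty$ is a bijection from the finite strongly self-absorbing algebras onto the infinite ones which embed unitally into $\Ch(\Wh)$.
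\end{stmt}

\begin{nproof}
Both uniqueness statements follow from \ref{comparison}. Next, suppose $B$ is idempotent, simple and $\Zh$-stable, with at most one tracial state. Then \ref{rigidity} applies to $\id_B\otimes\be_B$, so $B$ is strongly self-absorbing. Applying this to the Kirchberg algebra $K=T(A,\pi)$ of \ref{kumjian} proves (i). Together with Theorem \ref{forms}, it also proves (ii).

In the situation of (iii) we have $K\le\Dh\otimes\Oh_\infty$ by \ref{comparison}. The latter algebra embeds unitally into $\Ch(\Wh)$ by Theorem \ref{forms}, so (ii) applies.
\end{nproof}

\section{Greatest common factors}

\bn\label{lattice}
\begin{stmt}{Theorem}
Any two strongly self-absorbing algebras $\Dh$ and $\Eh$ have a greatest lower bound $\Dh\wedge\Eh$ for $\le$. It is unitally $\KK$-equivalent to $\Dh\star\Eh$, and it is finite if and only if at least one of $\Dh$ and $\Eh$ is finite. For any nonempty countable family $(\Eh_n)$ of strongly self-absorbing algebras,
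\begin{equation}\label{distributive}
\Dh\wedge\bigotimes_n\Eh_n\;\cong\;\bigotimes_n(\Dh\wedge\Eh_n).
\end{equation}
So the isomorphism classes of strongly self-absorbing algebras form a distributive lattice.
\end{stmt}

\begin{nproof}
By \ref{join}, $\Dh\star\Eh$ is idempotent and lies below $\Dh$ and $\Eh$ for $\preceq$. If $\Dh$ and $\Eh$ are both infinite, let $\Dh\wedge\Eh$ be the infinite strongly self-absorbing algebra associated to $\Dh\star\Eh$ by \ref{existence}(i). Otherwise let it be the finite one, which exists by \ref{existence}(iii). In either case $\Dh\wedge\Eh\le\Dh$ and $\Dh\wedge\Eh\le\Eh$, by \ref{comparison}.

Suppose $\Gh\le\Dh$ and $\Gh\le\Eh$. Then $\Gh\preceq\Dh\wedge\Eh$ by \ref{join}. If $\Dh\wedge\Eh$ is finite, then so is one of $\Dh$ and $\Eh$, and hence so is $\Gh$. Therefore $\Gh\le\Dh\wedge\Eh$ by \ref{comparison}.

For \eqref{distributive}, put $\Eh=\bigotimes_n\Eh_n$ and $\Gh=\bigotimes_n(\Dh\wedge\Eh_n)$. Since $\Gh$ is the supremum of the algebras $\Dh\wedge\Eh_n$, we have $\Gh\le\Dh\wedge\Eh$. Conversely, $\Gh$ is $(\Dh\star\Eh_n)$-local for each $n$. By \ref{join} this says that $\Gh\otimes C_\Dh$ is $\Eh_n$-local. So it is $\Eh$-local by \ref{order}, which in turn says that $\Dh\wedge\Eh\preceq\Gh$.

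If $\Gh$ is finite, then every $\Dh\wedge\Eh_n$ is finite. So $\Dh$ is finite or all $\Eh_n$ are finite, and in both cases $\Dh\wedge\Eh$ is finite. Now \ref{comparison} gives $\Dh\wedge\Eh\le\Gh$.
\end{nproof}

\bn\label{examples}
{\sc Examples:} (i) For distinct primes $p$ and $q$, the algebra $C_{\Mp}\otimes C_{M_{q^\infty}}$ satisfies the UCT and has trivial $\K$-theory. Hence $\Mp\wedge M_{q^\infty}\cong\Zh$. This reflects the description of $\Zh$ in \cite{RW} as a limit of copies of $\Mp\star M_{q^\infty}$.

(ii) If $\Eh$ is infinite and $\Eh\le\Qh\otimes\Oh_\infty$, then $\Eh\preceq\Qh$. So $\Eh\wedge\Qh$ is a quasidiagonal strongly self-absorbing algebra with $(\Eh\wedge\Qh)\otimes\Oh_\infty\cong\Eh$. The simplest case is $\Oh_\infty\wedge\Qh\cong\Zh$.

\section{Prime factors}

Throughout this section $p$ denotes a prime.

\bn\label{moore}
\begin{stmt}{Lemma}
For any $X$, the algebra $X\otimes C_{\Mp}$ is $\KK$-contractible if and only if $X\otimes\Oh_{p+1}$ is. Likewise, the first algebra satisfies the UCT if and only if the second does.
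\end{stmt}

\begin{nproof}
For either property, the algebras $Y$ such that $X\otimes Y$ has it form a closed class. So it suffices to show that a closed class contains $C_{\Mp}$ if and only if it contains $\Oh_{p+1}$.

The algebras $C_{M_{p^n}}$ satisfy the UCT and have $\K_0=0$ and $\K_1=p^{-n}\Z/\Z$. Their limit is $C_{\Mp}$. Consider $C_{M_p}$, the mapping cones of the inclusions $C_{M_{p^n}}\to C_{M_{p^{n+1}}}$, and the mapping cone of $C_{\Mp}\to C_{\Mp}\otimes M_p$. Each satisfies the UCT and has $\K$-theory $\Z/p$ in a single degree. Each is therefore $\KK$-equivalent to $\Oh_{p+1}$ or its suspension. The first two kinds give one implication, by induction and passage to the limit. The last cone gives the other.
\end{nproof}

\bn\label{primefactor}
For a strongly self-absorbing algebra $\Dh$, we call
\[
\Dh_{(p)}:=\Dh\wedge\Mp
\]
the \emph{prime factor} of $\Dh$ at $p$. It is finite and quasidiagonal, even if $\Dh$ is not.

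\begin{stmt}{Proposition}
Let $\Dh$ and $\Eh$ be strongly self-absorbing. Then $\Dh_{(p)}\le\Eh$ if and only if $\Eh\otimes\Oh_{p+1}$ is $\Dh$-stable. Consequently,
\[
\Dh_{(p)}\cong\Eh_{(p)}\iff\Dh\otimes\Oh_{p+1}\cong\Eh\otimes\Oh_{p+1}.
\]
\end{stmt}

\begin{nproof}
By \ref{comparison} and \ref{join}, $\Dh_{(p)}\le\Eh$ means that $\Eh\otimes C_\Dh\otimes C_{\Mp}\simeq0$. By \ref{moore}, this holds if and only if $\Eh\otimes\Oh_{p+1}$ is $\Dh$-local. A $\Dh$-stable algebra is $\Dh$-local, and for unital Kirchberg algebras the converse holds by \ref{rigidity}. This proves the first statement.

If $\Dh_{(p)}\cong\Eh_{(p)}$, it follows that $\Dh\otimes\Oh_{p+1}$ and $\Eh\otimes\Oh_{p+1}$ are both isomorphic to $\Dh\otimes\Eh\otimes\Oh_{p+1}$. Conversely, suppose they are isomorphic to each other. Then $\Dh_{(p)}\le\Eh$, and so $\Dh_{(p)}\le\Eh_{(p)}$. The reverse inequality holds by symmetry.
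\end{nproof}

\smallskip
In particular, $\Dh_{(p)}\cong\Zh$ exactly when $\Dh\otimes\Oh_{p+1}\cong\Oh_{p+1}$, and $\Dh_{(p)}\cong\Mp$ exactly when $\Dh\otimes\Oh_{p+1}\cong\Oh_2$.

\bn\label{factorisation}
\begin{stmt}{Theorem}
Let $\Dh$ and $\Eh$ be strongly self-absorbing.
\begin{itemize}
\item[(i)] $\bigotimes_p\Dh_{(p)}$ is the largest quasidiagonal strongly self-absorbing algebra absorbed by $\Dh$.
\item[(ii)] The map $\Dh\mapsto(\Dh_{(p)})_p$ is an order isomorphism from the quasidiagonal strongly self-absorbing algebras onto the families $(\Gh_p)_p$ of strongly self-absorbing algebras with $\Gh_p\le\Mp$. Its inverse is the tensor product.
\item[(iii)] $\Dh\cong\Eh$ if and only if $\Dh\otimes\Qh\cong\Eh\otimes\Qh$ and $\Dh\otimes\Oh_{p+1}\cong\Eh\otimes\Oh_{p+1}$ for every $p$.
\end{itemize}
\end{stmt}

\begin{nproof}
(i) Since $\Qh\cong\bigotimes_p\Mp$, formula \eqref{distributive} gives $\bigotimes_p\Dh_{(p)}\cong\Dh\wedge\Qh$. The quasidiagonal strongly self-absorbing algebras are those below $\Qh$.

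(ii) By (i), a quasidiagonal $\Dh$ is the tensor product of its prime factors. Given a family $(\Gh_q)_q$, the algebra $\Gh=\bigotimes_q\Gh_q$ lies below $\Qh$. For $q\ne p$ we have $\Gh_q\wedge\Mp\cong\Zh$ by \ref{examples}(i). So \eqref{distributive} gives $\Gh_{(p)}\cong\Gh_p$. Both maps clearly preserve the order.

(iii) Assume the conditions. By \ref{primefactor} and (i), $\Dh\wedge\Qh\cong\Eh\wedge\Qh\le\Eh$. Also $\Dh\le\Eh\otimes\Qh$, so
\[
\Dh\cong\Dh\wedge(\Eh\otimes\Qh)\cong(\Dh\wedge\Eh)\otimes(\Dh\wedge\Qh)\le\Eh .
\]
By symmetry $\Eh\le\Dh$, whence $\Dh\cong\Eh$. The converse is trivial.
\end{nproof}

\section{$\K$-theory and classification}

\bn\label{nilpotence}
Without the UCT we cannot exclude torsion in $\K_0(\Dh)$. The next lemma shows that it does no harm for our purposes. It is a direct consequence of May's nilpotence conjecture, proved by Mathew, Naumann and Noel (\cite{MNN}): for an $E_\infty$ ring spectrum $R$, each element in the kernel of the Hurewicz map $\pi_*R\to H_*(R;\Z)$ is nilpotent.

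\begin{stmt}{Lemma}
Let $\Dh$ be strongly self-absorbing and let $p$ be a prime. If $px-[\be_\Dh]$ has finite order for some $x\in\K_0(\Dh)$, then $\Mp\le\Dh$.
\end{stmt}

\begin{nproof}
Dadarlat and Pennig (\cite{DP}) construct a commutative symmetric ring spectrum $R$ over $KU$ with $\pi_0R=\K_0(\Dh)$ and unit $[\be_\Dh]$. Its integral homology is a module over $H_*(KU;\Z)$, which is a $\Q$-algebra. So torsion elements of $\K_0(\Dh)$ lie in the Hurewicz kernel, and are nilpotent. It follows that $px$ is invertible in the ring $\K_0(\Dh)$. Hence $[\be_\Dh]=py$ for some $y$.

The invertible class of $\id_\Dh\otimes\be_\Dh$ in $\KK(\Dh,\Dh\otimes\Dh)$ then equals $p\,(\id_\Dh\otimes y)$. So $p$ is invertible in $\KK(\Dh,\Dh)$, which means that $\Dh$ is $M_p$-local. By \ref{order} it is $\Mp$-local, and \ref{comparison} applies.
\end{nproof}

\bn\label{projectionless}
We call a unital algebra projectionless if its only projections are $0$ and $\be$. For earlier results on strongly self-absorbing algebras with projections, see \cite{DR}.

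\begin{stmt}{Theorem}
A quasidiagonal strongly self-absorbing algebra is projectionless or absorbs $\Mp$ for some prime $p$. For any strongly self-absorbing $\Dh$, each prime factor $\Dh_{(p)}$ is projectionless or isomorphic to $\Mp$.
\end{stmt}

\begin{nproof}
Let $\Gh$ be quasidiagonal and strongly self-absorbing, with trace $\tau$. Since $\Gh\otimes\Qh\cong\Qh$, the trace induces an isomorphism $\K_0(\Gh)\otimes\Q\to\Q$. So $\tau_*$ takes rational values on $\K_0(\Gh)$, and its kernel is the torsion subgroup.

Suppose $\Gh$ has a nontrivial projection. As $\tau$ is faithful, the range of $\tau_*$ is then a subgroup of $\Q$ strictly containing $\Z$. Thus $\tau_*(x)=1/p$ for some $x$ and some prime $p$. Now $px-[\be_\Gh]$ has finite order, and $\Mp\le\Gh$ by \ref{nilpotence}.

If $\Dh_{(p)}$ has a nontrivial projection, we obtain $M_{q^\infty}\le\Dh_{(p)}\le\Mp$ for some prime $q$. This forces $q=p$ and $\Dh_{(p)}\cong\Mp$.
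\end{nproof}

\bn\label{equivalences}
\begin{stmt}{Theorem}
The following statements are equivalent:
\begin{itemize}
\item[(i)] Every quasidiagonal strongly self-absorbing algebra is $\Zh$ or a UHF algebra of infinite type.
\item[(ii)] $\Zh$ is the only projectionless quasidiagonal strongly self-absorbing algebra.
\item[(iii)] For each prime $p$, the only strongly self-absorbing algebras which embed unitally into $\Mp$ are $\Zh$ and $\Mp$.
\item[(iv)] Every strongly self-absorbing algebra which embeds unitally into $(\Qh\otimes\Oh_\infty)_\omega$ is a known one.
\item[(v)] For every strongly self-absorbing $\Dh$ and every prime $p$, the algebra $\Dh\otimes\Oh_{p+1}$ satisfies the UCT.
\end{itemize}
\end{stmt}

\begin{nproof}
The implications (iv) $\Rightarrow$ (i) $\Rightarrow$ (ii) are clear. If $\Gh\le\Mp$, then $\Gh\cong\Gh_{(p)}$, so (ii) $\Rightarrow$ (iii) follows from \ref{projectionless}.

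(iii) $\Rightarrow$ (iv): Let $\Dh\le\Qh\otimes\Oh_\infty$. Then $\Qh\preceq\Dh\otimes\Qh\preceq\Qh$. By \ref{comparison}, $\Dh\otimes\Qh$ is isomorphic to $\Qh$ if $\Dh$ is finite, and to $\Qh\otimes\Oh_\infty$ if $\Dh$ is infinite. By (iii), $\Uh=\bigotimes_p\Dh_{(p)}$ is $\Zh$ or a UHF algebra of infinite type. It has the same prime factors as $\Dh$, so $\Uh\otimes\Oh_{p+1}\cong\Dh\otimes\Oh_{p+1}$ for all $p$. Now \ref{factorisation}(iii) gives $\Dh\cong\Uh$ in the finite case and $\Dh\cong\Uh\otimes\Oh_\infty$ in the infinite case.

(iii) $\Rightarrow$ (v): By the remark after \ref{primefactor}, $\Dh\otimes\Oh_{p+1}$ is $\Oh_{p+1}$ or $\Oh_2$.

(v) $\Rightarrow$ (iii): Let $\Gh\le\Mp$. By (v), the mapping cone $C_\Gh\otimes\Oh_{p+1}$ satisfies the UCT. By \ref{moore} and \ref{join}, so does $C_{\Gh\star\Mp}$, and hence so does $\Gh\star\Mp\simeq\Gh$. Thus $\Gh$ is a known algebra (\cite{TWW}). Of these, only $\Zh$ and $\Mp$ embed unitally into $\Mp$.
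\end{nproof}

\bn
For the question of Toms and Winter in its original form, we obtain the following.

\begin{stmt}{Corollary}
The following statements are equivalent:
\begin{itemize}
\item[(i)] $\Zh$ and the UHF algebras of infinite type are the only finite strongly self-absorbing algebras.
\item[(ii)] Every strongly self-absorbing algebra which embeds unitally into $\Ch(\Wh)$ is a known one.
\item[(iii)] Every finite strongly self-absorbing algebra is quasidiagonal, and $\Dh\otimes\Oh_{p+1}$ satisfies the UCT for all primes $p$ and all strongly self-absorbing $\Dh$, finite or infinite.
\end{itemize}
\end{stmt}

\begin{nproof}
By \ref{existence}, the algebras in (ii) are the finite strongly self-absorbing algebras and their tensor products with $\Oh_\infty$. This gives (i) $\Leftrightarrow$ (ii). Theorem \ref{equivalences} gives (i) $\Leftrightarrow$ (iii).
\end{nproof}

\bn
Theorem \ref{forms} also shows how \ref{equivalences}(iii) relates to the general UCT problem. If strong self-absorption is dropped, the corresponding statement about tensor factors of $\Mp$ is the whole UCT problem modulo $p$.

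\begin{stmt}{Proposition}
For a prime $p$, the following are equivalent:
\begin{itemize}
\item[(i)] $X\otimes\Oh_{p+1}$ satisfies the UCT for every separable nuclear $X$.
\item[(ii)] If $B$ is unital and $\Zh$-stable, $B\otimes\Mp\cong\Mp$, and the unit map $\C\to B$ induces an isomorphism on $\K$-theory, then $B\cong\Zh$.
\end{itemize}
\end{stmt}

\begin{nproof}
(i) $\Rightarrow$ (ii): Such a $B$ is simple and has a unique tracial state. The algebra $C_B\otimes\Oh_{p+1}$ has trivial $\K$-theory, so it is $\KK$-contractible by (i). By \ref{moore}, $C_B\simeq C_B\otimes\Mp$. The latter is the mapping cone of a unital endomorphism of $\Mp$, so it is $\KK$-contractible. Thus \ref{rigidity} applies to the embedding $\Zh\to B\otimes\Zh\cong B$.

(ii) $\Rightarrow$ (i): Choose a commutative $X_0$ with $\K_*(X_0)\cong\K_{*+1}(X)$. The UCT for $X_0$ realises this isomorphism as the boundary map of an extension
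\[
0\to X\otimes\Kh\to X'\to X_0\to0 .
\]
Then $\K_*(X')=0$. It suffices to show that $Y=X'\otimes\Oh_{p+1}$ is $\KK$-contractible. Note that $\K_*(Y)=0$ and $Y\otimes\Mp\simeq0$.

Let $Y^+$ be obtained by adjoining a new unit, and let $K=T(Y^+,\pi)$ be as in \ref{kumjian}. The character of $Y^+$ gives a unital class in $\KK(K,\Oh_\infty)$. So $K$ embeds unitally into $\Oh_\infty$, and hence into $\Ch(\Wh)$. Let $B$ be the algebra provided by Theorem \ref{forms}; it is unitally $\KK$-equivalent to $Y^+$. Since $Y\otimes\Mp\simeq0$, the algebra $\Mp$ is $B$-local, and \ref{rigidity} gives $B\otimes\Mp\cong\Mp$. By (ii), $B\cong\Zh$. So $\C\to Y^+$ is a $\KK$-equivalence, and $Y\simeq0$.
\end{nproof}

\bn
By Theorem \ref{factorisation}, the classification of strongly self-absorbing algebras comes down to one problem for each prime and one problem about $\Qh$-stable algebras. We close with the first of these, and with the part of the second which Theorem \ref{existence} isolates.

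\smallskip\noindent
{\sc Question:} Is $\Zh$ the only projectionless strongly self-absorbing algebra which embeds unitally into $\Mp$? Does every strongly self-absorbing algebra other than $\Oh_2$ embed unitally into $\Ch(\Wh)$?

\begin{thebibliography}{EGLN}

\bibitem[BF]{BF} P.~Balmer and G.~Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proc. Lond. Math. Soc. \textbf{102} (2011).

\bibitem[CE]{CE} J.~Castillejos and S.~Evington, \emph{Nuclear dimension of simple stably projectionless $C^*$-algebras}, Anal. PDE \textbf{13} (2020).

\bibitem[DP]{DP} M.~Dadarlat and U.~Pennig, \emph{Unit spectra of $K$-theory from strongly self-absorbing $C^*$-algebras}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[DR]{DR} M.~Dadarlat and M.~R{\o}rdam, \emph{Strongly self-absorbing $C^*$-algebras which contain a nontrivial projection}, M\"unster J. Math. \textbf{2} (2009).

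\bibitem[DW]{DW} M.~Dadarlat and W.~Winter, \emph{On the $KK$-theory of strongly self-absorbing $C^*$-algebras}, Math. Scand. \textbf{104} (2009).

\bibitem[EGLN]{EGLN} G.~A. Elliott, G.~Gong, H.~Lin and Z.~Niu, \emph{The classification of simple separable $KK$-contractible $C^*$-algebras with finite nuclear dimension}, J. Geom. Phys. \textbf{158} (2020).

\bibitem[FH]{FH} I.~Farah and B.~Hart, \emph{Countable saturation of corona algebras}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{35} (2013).

\bibitem[J]{J} B.~Jacelon, \emph{A simple, monotracial, stably projectionless $C^*$-algebra}, J. Lond. Math. Soc. \textbf{87} (2013).

\bibitem[Ku]{Ku} A.~Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. \textbf{217} (2004).

\bibitem[L1]{L1} H.~Lin, \emph{Simple $C^*$-algebras with continuous scales and simple corona algebras}, Proc. Amer. Math. Soc. \textbf{112} (1991).

\bibitem[L2]{L2} H.~Lin, \emph{Simple corona $C^*$-algebras}, Proc. Amer. Math. Soc. \textbf{132} (2004).

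\bibitem[LN]{LN} H.~Lin and P.~W. Ng, \emph{Extensions of $C^*$-algebras by a small ideal}, Int. Math. Res. Not. (2023).

\bibitem[MNN]{MNN} A.~Mathew, N.~Naumann and J.~Noel, \emph{On a nilpotence conjecture of J.~P. May}, J. Topol. \textbf{8} (2015).

\bibitem[N]{N} N.~Nawata, \emph{A characterization of the Razak--Jacelon algebra}, Anal. PDE \textbf{16} (2023).

\bibitem[Pe]{Pe} G.~K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem[Ph]{Ph} N.~C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. \textbf{5} (2000).

\bibitem[Pi]{Pi} M.~V. Pimsner, \emph{A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$}, in: Free probability theory, Fields Inst. Commun. \textbf{12}, 1997.

\bibitem[R]{R} M.~R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

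\bibitem[RW]{RW} M.~R{\o}rdam and W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem[RS]{RS} J.~Rosenberg and C.~Schochet, \emph{The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. \textbf{55} (1987).

\bibitem[S]{S} C.~Schafhauser, \emph{$KK$-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.

\bibitem[STW]{STW} C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[TWW]{TWW} A.~Tikuisis, S.~White and W.~Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. \textbf{185} (2017).

\bibitem[TW]{TW} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[W1]{W1} W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras are $\Zh$-stable}, J. Noncommut. Geom. \textbf{5} (2011).

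\bibitem[W2]{W2} W.~Winter, \emph{QDQ vs.\ UCT}, arXiv:1603.01493.

\end{thebibliography}

\end{document}
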